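\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\K{\mathbb{K}}
\newcommand\M{\mathbb{M}}
\newcommand\cM{\mathcal{M}}
\newcommand\e{{\rm e}}
\newcommand\ii{{\rm i}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[cb-frames for higher rank lattices]
{cb-frames for non-commutative $L_p$-spaces of higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $1<p<\infty$, the non-commutative $L_p$-space of the
group von Neumann algebra $VN(SL_3(\Z))$ has a cb-frame, or equivalently
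the completely bounded approximation property, if and only if
$4/3\le p\le 4$. The ``only if'' part is due to Lafforgue and de la Salle,
and the converse was open for every $p\ne2$. The approximating maps are
completely contractive Fourier multipliers built from the mixed
discriminant. We show that such multipliers exist for every countable
subgroup of $SL_3(\K)$, over any field $\K$. Finally, we show that the
property fails for lattices in $SL_n(\R)$ when $p>2+2/(n-2)$. Therefore,
for $n\ge4$, the factor $VN(PSL_n(\Z))$ is not isomorphic to
$VN(SL_3(\Z))$, and does not embed into it.
\end{abstract}


\keywords{completely bounded approximation property, cb-frame, cb-basis,
non-commutative $L_p$-space, higher rank lattice, mixed discriminant.}

\maketitle

\section{Introduction}

In \cite{LR}, Liu and Ruan brought the frames of Banach space theory to
operator spaces. A \emph{cb-frame} for an operator space $X$ is a sequence
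$(x_n,f_n)\subset X\times X^*$ for which the maps
\[
S_m(x)=\sum_{n=1}^m f_n(x)x_n
\]
converge pointwise to the identity and satisfy
$\sup_m\|S_m\|_{cb}<\infty$. A biorthogonal cb-frame is a \emph{cb-basis}
in the sense of \cite{JNRX}. By \cite[Theorem 3.1]{LR}, the separable
operator spaces with a cb-frame are exactly those with the
\emph{completely bounded approximation property} (\emph{CBAP}), i.e. those
whose identity is a pointwise limit of finite-rank maps with uniformly
bounded cb-norms. If the bound can be taken to be $1$, the space has the
\emph{completely contractive approximation property} (\emph{CCAP}).

It is natural to ask for which discrete groups $\Gamma$ and which
$1<p<\infty$ the space $L_p(VN(\Gamma))$ has a cb-frame. As is noted in
\cite[Section 3]{LR}, this holds for all $p$ if $\Gamma$ is weakly
amenable. By Junge and Ruan \cite{JR}, it also holds if $\Gamma$ is
residually finite and has the approximation property (AP) of Haagerup and
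Kraus \cite{HK}. The first counterexamples were found by Lafforgue and de
la Salle \cite{LS}, who proved that $L_p(VN(SL_3(\Z)))$ fails the CBAP for
$p>4$ and for $p<4/3$. In particular, $SL_3(\Z)$ does not have the AP. De
Laat and de la Salle \cite{dLS} then showed that for $SL_{2n+1}(\Z)$ the
failure extends to $p>2+2/n$, as had been proved in \cite{LS} for
non-archimedean lattices.

These results leave open whether $L_p(VN(SL_3(\Z)))$ has the CBAP for any
$p\ne2$. The interest of this problem comes from Connes' rigidity
conjecture, which predicts that the factors $VN(PSL_n(\Z))$, $n\ge3$, are
pairwise non-isomorphic. The set of $p$ for which $L_p(M)$ has the CBAP
depends only on the von Neumann algebra $M$, so a positive answer would
distinguish $n=3$ from all large $n$ (see \cite{LS,PRS,S1}). Recent work
has brought out several difficulties. De la Salle \cite{S2} showed that the
CBAP for $SL_n(\Z)$ implies a form of the Kakeya conjecture, in a dimension
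growing with $n$. Even the weaker approximation by Schur multipliers is
recorded as an open problem in \cite{GLP}, and by \cite{GPPW} a bound for
Schur multipliers need not transfer to Fourier multipliers.

In Section 2, we solve the problem. We show in Theorem \ref{th:1} that
$L_p(VN(SL_3(\Z)))$ has the CCAP in the whole remaining range
$4/3\le p\le4$, and that it has a cb-frame consisting of group elements.
The main point is that the functions
\begin{equation}\label{eq:1}
g\longmapsto\Big(\frac{\Tr(gg^*)\,\Tr((gg^*)^{-1})}{9}\Big)^{-t},
\qquad t>0,
\end{equation}
are completely contractive Fourier multipliers of $L_4$. Property (T)
rules out Haagerup's method \cite{Ha}, which needs a proper invariant
kernel of negative type in two variables. We use instead a symmetric
invariant kernel in three variables, which is of negative type in any two
of them. Such a kernel makes the derivative of $\|x\|_4^4$ along the
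semigroup equal to minus a sum of squares.

In Section 3, we extend this to all countable subgroups of $SL_3(\K)$ for
an arbitrary field $\K$ (Theorem \ref{th:2}). For lattices, we obtain in
Theorem \ref{th:3} that a cb-frame exists if and only if a cb-basis exists,
if and only if $4/3\le p\le4$.

Together with \cite{dLS}, Theorem \ref{th:1} separates $VN(SL_3(\Z))$ from
$VN(PSL_n(\Z))$ for $n\ge5$. To reach $n=4$, we show in Theorem \ref{th:4}
that lattices in $SL_n(\R)$ fail the CBAP as soon as $p>2+2/(n-2)$. We
conclude in Theorem \ref{th:5} that, for every $n\ge4$, $VN(PSL_n(\Z))$
does not embed into $VN(SL_3(\Z))$.

\section{Cb-frame for $L_p(VN(SL_3(\Z)))$}

Let $\Gamma$ be a countable group, $\lambda$ its left regular
representation and $\tau$ the canonical trace on $VN(\Gamma)$. We write
$\delta_g(x)=\tau(x\lambda_g^*)$. A function $\varphi:\Gamma\to\C$ defines
the Fourier multiplier $T_\varphi(\lambda_g)=\varphi(g)\lambda_g$. We give
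$L_p(VN(\Gamma))$ Pisier's operator space structure \cite{Pi}, for which
the cb-norm of a map $T$ is
\[
\|T\|_{cb,p}=\sup_{k\ge1}\big\|\mathrm{id}\otimes T:
L_p(\M_k\otimes VN(\Gamma))\to L_p(\M_k\otimes VN(\Gamma))\big\|.
\]
This section is devoted to the following theorem.

\begin{theorem}\label{th:1}
Let $\Gamma=SL_3(\Z)$. There is a sequence of finitely supported functions
$\varphi_k:\Gamma\to\C$ such that
\begin{enumerate}
\item[(i)] $\varphi_k(g)\to1$ for all $g\in\Gamma$;
\item[(ii)] $\|T_{\varphi_k}\|_{cb,p}\le1$ for all $k$ and all
$4/3\le p\le4$.
\end{enumerate}
Consequently, for these $p$, the space $L_p(VN(\Gamma))$ has the CCAP and
has a cb-frame of the form $(\lambda_{g_n},a_n\delta_{g_n})$ with
$g_n\in\Gamma$ and $a_n\in\C$.
\end{theorem}

We divide the proof into three lemmas. For any countable group $\Gamma$,
let $\cM$ be the space of functions $\varphi$ on $\Gamma$ with
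$\|\varphi\|_{\cM}=\|T_\varphi\|_{cb,4}<\infty$. We need the following
standard facts.
\begin{enumerate}
\item[(M1)] $\cM$ is a Banach algebra under pointwise multiplication, its
unit ball is closed under pointwise limits, and
$\|\varphi\|_\infty\le\|\varphi\|_{\cM}\le\|\varphi\|_{\ell_1}$.
\item[(M2)] If $\varphi(g)=\langle\pi(g)\xi,\eta\rangle$ for a unitary
representation $\pi$, then $\|\varphi\|_{\cM}\le\|\xi\|\|\eta\|$.
\item[(M3)] $\|T_\varphi\|_{cb,p}\le\|\varphi\|_{\cM}$ for $4/3\le p\le4$,
by duality and interpolation.
\end{enumerate}

Let us call $F:\Gamma^3\to\R$ a \emph{negative triple kernel} if
\begin{enumerate}
\item[(F1)] $F$ is symmetric in its three variables, $F(e,e,e)=0$, and
$F(sg,sh,sk)=F(g,h,k)$ for all $s,g,h,k\in\Gamma$;
\item[(F2)] the kernel $Q(g,h)=F(g,e,e)+F(h,e,e)-F(g,h,e)$ is positive
semidefinite on $\Gamma\times\Gamma$.
\end{enumerate}
We associate to $F$ the function
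\[
\ell(g)=F(g,e,e)+F(g^{-1},e,e).
\]
Clearly $\ell(g)=\ell(g^{-1})$. Since $F(g,g,e)=F(g^{-1},e,e)$, we also
have $\ell(g)=Q(g,g)+Q(g^{-1},g^{-1})\ge0$.

Our basic example is the logarithm of the mixed discriminant of $gg^*$,
$hh^*$ and $kk^*$. For it, (F2) combines two classical facts: Alexandrov's
inequality for mixed discriminants (see \cite{Ba}), and the negative type
of $\log\cosh$ of the distance in real hyperbolic space \cite{FH}. We give
a direct calculation. Let $e_1,e_2,e_3$ be the standard basis of $\C^3$.

\begin{lemma}\label{le:1}
The formula
\[
F(g,h,k)=\log\Big(\frac16\sum_{i,j,l=1}^3|\det(ge_i,he_j,ke_l)|^2\Big)
\]
defines a negative triple kernel on every subgroup of $SL_3(\C)$, and
\begin{equation}\label{eq:2}
\ell(g)=\log\frac{\Tr(gg^*)}3+\log\frac{\Tr((gg^*)^{-1})}3 .
\end{equation}
Both terms in \eqref{eq:2} are non-negative.
\end{lemma}

\begin{proof}
Condition (F1) is clear. Put $A=gg^*$ and $B=hh^*$. For $a,b\in\C^3$ we
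have
$\sum_l|\det(a,b,e_l)|^2=\|a\|^2\|b\|^2-|\langle a,b\rangle|^2$. Hence
\[
F(g,h,e)=\log\frac{\Tr A\,\Tr B-\Tr(AB)}6,\qquad
F(g,e,e)=\log\frac{\Tr A}3 .
\]
This gives \eqref{eq:2}, and $\Tr A\ge3$ because $\det A=1$. Let
$A_0=A/\Tr A-\frac13I$, and define $B_0$ in the same way. Then
\[
\frac{\Tr(AB)}{\Tr A\,\Tr B}=\frac13+\Tr(A_0B_0).
\]
In particular $\Tr(A_0^2)<2/3$ and $\Tr(B_0^2)<2/3$. It follows that
\[
Q(g,h)=-\log\Big(1-\frac32\Tr(A_0B_0)\Big)
=\sum_{r=1}^\infty\frac1r\Big(\frac32\Tr(A_0B_0)\Big)^r .
\]
The kernel $\Tr(A_0B_0)$ is positive semidefinite. By Schur's product
theorem so are its powers, and (F2) follows.
\end{proof}

\begin{lemma}\label{le:2}
Let $F$ be a negative triple kernel on a countable group $\Gamma$. Then
$\|\e^{-z\ell}\|_{\cM}\le1$ whenever $|\arg z|\le\pi/3$.
\end{lemma}

\begin{proof}
We can write $z=t\zeta$ with $t\ge0$, $\zeta+\bar\zeta=1$ and
$|\zeta|\le1$. Let $x=\sum_gx(g)\otimes\lambda_g$ be a finite sum with
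$x(g)\in\M_k$, and let $x_t=(\mathrm{id}\otimes T_{\e^{-t\zeta\ell}})(x)$.
We show that $\|x_t\|_4^4$ is non-increasing in $t$. Since $x$ is arbitrary
and the multipliers form a semigroup, it suffices to consider the
derivative at $t=0$.

For $s=(s_1,s_2,s_3,s_4)\in\Gamma^4$, put
\[
W(s)=\Tr\big(x(s_1^{-1}s_2)\,x(s_3^{-1}s_2)^*\,
x(s_3^{-1}s_4)\,x(s_1^{-1}s_4)^*\big).
\]
We think of $s$ as a quadrilateral and read its indices modulo $4$. All
functions of $s$ below are invariant under the diagonal left action of
$\Gamma$, and $\sum_s$ denotes the sum over the orbits. This sum can be
computed by setting any one of the four vertices equal to $e$. Only
finitely many orbits have $W(s)\ne0$, and
\[
\|x\|_4^4=(\Tr\otimes\tau)(xx^*xx^*)=\sum_sW(s).
\]
Let $\zeta_j=\zeta$ for odd $j$ and $\zeta_j=\bar\zeta$ for even $j$, so
that $\zeta_{j-1}=\bar\zeta_j=1-\zeta_j$. Then
\begin{equation}\label{eq:3}
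\frac{d}{dt}\Big|_{t=0}\|x_t\|_4^4
=-\sum_s\Big(\sum_{j=1}^4\zeta_j\,\ell(s_j^{-1}s_{j+1})\Big)W(s).
\end{equation}

We first note that, when two opposite vertices are fixed, $W$ is a positive
semidefinite kernel in the other two. Indeed,
\[
W(s)=\Tr\big(c(s_1)^*c(s_3)\big)=\Tr\big(c'(s_2)c'(s_4)^*\big),
\]
where $c(u)=x(u^{-1}s_2)^*x(u^{-1}s_4)$ and
$c'(v)=x(s_1^{-1}v)x(s_3^{-1}v)^*$. Suppose that an invariant function
$\Psi$ is a positive semidefinite kernel in $(s_{j-1},s_{j+1})$ for each
fixed $(s_j,s_{j+2})$. Setting $s_j=e$ and summing first over $s_{j-1}$
and $s_{j+1}$, we get from Schur's product theorem that
\begin{equation}\label{eq:4}
\sum_s\Psi(s)W(s)\ge0 .
\end{equation}

Now we write the inner sum in \eqref{eq:3} as a sum of four such kernels.
By (F2) there is a map $b$ from $\Gamma$ into a complex Hilbert space with
$Q(g,h)=\langle b(g),b(h)\rangle$. We take the inner product linear in its
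first variable. For indices $j,m,n$, put
\[
b_{jm}=b(s_j^{-1}s_m),\quad
\rho_{mj}=F(s_m,s_j,s_j),\quad
F_j=F(s_{j+1},s_{j+2},s_{j+3}).
\]
By (F1) we have
\begin{equation}\label{eq:5}
\ell(s_j^{-1}s_m)=\rho_{mj}+\rho_{jm},\qquad
\langle b_{jm},b_{jn}\rangle=\rho_{mj}+\rho_{nj}-F(s_m,s_n,s_j).
\end{equation}
Define
\[
\Psi_j=\big\langle b_{j,j-1}-\zeta_{j-1}b_{j,j+2},\
b_{j,j+1}-\zeta_{j-1}b_{j,j+2}\big\rangle
+(1-|\zeta|^2)\|b_{j,j+2}\|^2 .
\]
For fixed $(s_j,s_{j+2})$, this is a Gram kernel in $(s_{j-1},s_{j+1})$
plus a non-negative constant, so \eqref{eq:4} applies to it. Expanding by
\eqref{eq:5}, we obtain
\begin{align*}
\Psi_j&=\langle b_{j,j-1},b_{j,j+1}\rangle
-\zeta_j\langle b_{j,j-1},b_{j,j+2}\rangle
-\zeta_{j-1}\langle b_{j,j+2},b_{j,j+1}\rangle+\|b_{j,j+2}\|^2\\
&=(\rho_{j-1,j}+\rho_{j+1,j}-F_{j+2})
-\zeta_j(\rho_{j-1,j}+\rho_{j+2,j}-F_{j+1})\\
&\qquad-\zeta_{j-1}(\rho_{j+2,j}+\rho_{j+1,j}-F_{j-1})
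+(2\rho_{j+2,j}-\rho_{j,j+2})\\
&=(\zeta_{j-1}\rho_{j-1,j}+\zeta_j\rho_{j+1,j})
+(\rho_{j+2,j}-\rho_{j,j+2})\\
&\qquad+(\zeta_jF_{j+1}+\zeta_{j-1}F_{j-1}-F_{j+2}).
\end{align*}
Let us sum the last expression over $j$. The second brackets cancel in
pairs. The third brackets also cancel, since $F_m$ occurs with total
coefficient $\zeta_{m-1}+\zeta_m-1=0$. Therefore
\[
\sum_{j=1}^4\Psi_j=\sum_{j=1}^4\zeta_j(\rho_{j,j+1}+\rho_{j+1,j})
=\sum_{j=1}^4\zeta_j\,\ell(s_j^{-1}s_{j+1}).
\]
By \eqref{eq:3} and \eqref{eq:4}, the derivative is non-positive.
\end{proof}

It remains to cut down the supports. We use analytic continuation in the
parameter, a device familiar from proofs of weak amenability (see
\cite{DH,GHW}). Let $\cM_\ell$ be the closure in $\cM$ of the subspace of
those $\varphi\in\cM$ on whose support $\ell$ is bounded.

\begin{lemma}\label{le:3}
Let $F$ be a negative triple kernel on $\Gamma$, and suppose that
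$\e^{-t\ell}\in\cM_\ell$ for all sufficiently large real $t$. Then there is
a sequence $(\varphi_k)$ in the unit ball of $\cM$, converging pointwise to
$1$, such that $\ell$ is bounded on the support of each $\varphi_k$.
\end{lemma}

\begin{proof}
Let $\Sigma=\{z\ne0:|\arg z|<\pi/3\}$. If the closed disc of radius $r$
around $z_0$ lies in $\Sigma$, then pointwise on $\Gamma$
\[
\frac{(-\ell)^m\e^{-z_0\ell}}{m!}
=\frac1{2\pi r^m}\int_{-\pi}^{\pi}
\e^{-\ii m\theta}\,\e^{-(z_0+r\e^{\ii\theta})\ell}\,d\theta .
\]
By Lemma \ref{le:2} and (M1), this function has norm at most $r^{-m}$ in
$\cM$. Hence $z\mapsto\e^{-z\ell}$ is holomorphic from $\Sigma$ into $\cM$.
Its composition with the quotient map $\cM\to\cM/\cM_\ell$ vanishes on a
half-line, and thus on all of $\Sigma$. So for each $k$ there is
$\psi_k\in\cM$, with $\ell$ bounded on its support, such that
$\|\psi_k-\e^{-\ell/k}\|_{\cM}\le1/k$. We take
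$\varphi_k=(1+1/k)^{-1}\psi_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:1}]
Let $\ell$ be given by \eqref{eq:2}. Since $\Tr(gg^*)$ is the sum of the
squares of nine integers, $\ell$ is bounded only on finite subsets of
$SL_3(\Z)$, and $\e^{-t\ell}\in\ell_1(\Gamma)\subset\cM_\ell$ for $t\ge5$.
Lemma \ref{le:1}, Lemma \ref{le:3} and (M3) now give (i) and (ii), and
hence the CCAP.

For the cb-frame we use Pe{\l}czy\'nski's repetition technique, as in
\cite{LR}. Put $\varphi_0=0$. Let $E_k$ be a non-empty finite set
containing the support of $\varphi_k-\varphi_{k-1}$, and let $N_k=k|E_k|$.
The $k$-th block of the frame is the list
\[
\big(\lambda_g,\ N_k^{-1}(\varphi_k(g)-\varphi_{k-1}(g))\,\delta_g\big),
\qquad g\in E_k,
\]
repeated $N_k$ times. An initial sum which ends in the $k$-th block differs
from a convex combination of $T_{\varphi_{k-1}}$ and $T_{\varphi_k}$ by a
multiplier whose symbol has $\ell_1$-norm at most $2/k$. So the initial
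sums have cb-norm at most $3$ and converge pointwise to the identity.
\end{proof}

\begin{remark}
On a free group, half the total length of the subtree spanned by $g,h,k$ is
a negative triple kernel, and $\ell$ is the word length. Thus \eqref{eq:1}
plays the role which Haagerup's semigroup $\e^{-t|g|}$ plays in the
cb-frame of \cite[Section 2]{LR}. The difference is that, by property (T),
the functions \eqref{eq:1} are not positive definite on $SL_3(\Z)$ for
small $t$. Counting quadrilaterals has been used before in this geometry,
by Ramagge, Robertson and Steger \cite{RRS} in their proof of the Haagerup
inequality for $\tilde A_2$-buildings.
\end{remark}

\section{Cb-frame, cb-basis and subgroups of $SL_3(\K)$}

In this section, we show that Theorem \ref{th:1} depends neither on the
field nor on discreteness, and we then settle the case of lattices. We
first need a non-archimedean version of Lemma \ref{le:1}. The kernel below
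is known from the study of configurations of points in affine buildings
(see \cite{Le}).

Let $|\cdot|$ be a discrete non-archimedean absolute value on a field $\K$,
normalized so that $\log|a|\in\Z$ for $a\ne0$. For an element of $\K^3$,
$\bigwedge^2\K^3$ or $\M_3(\K)$, let $\|\cdot\|$ be the largest absolute
value of its coordinates.

\begin{lemma}\label{le:4}
The formula
\[
F(g,h,k)=\log\max_{i,j,l}|\det(ge_i,he_j,ke_l)|
\]
defines a negative triple kernel on every subgroup of $SL_3(\K)$, and
$\ell(g)=\log\|g\|+\log\|g^{-1}\|$. Both terms are non-negative integers.
\end{lemma}

\begin{proof}
Condition (F1) is clear. We have $F(g,e,e)=\log\|g\|$, which is
non-negative because $1=|\det g|\le\|g\|^3$. Moreover $Q=-\log d$, where
\[
d(g,h)=\frac{\max_{i,j}\|ge_i\wedge he_j\|}{\|g\|\|h\|}\in(0,1].
\]
For $a,b,c\in\K^3$ with $c\ne0$, we claim that
\begin{equation}\label{eq:6}
\|c\|\|a\wedge b\|\le\max\{\|b\|\|a\wedge c\|,\ \|a\|\|c\wedge b\|\}.
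\end{equation}
Choose $m$ with $|c_m|=\|c\|$, and let $a'=a-(a_m/c_m)c$. Then
$\|a'\|\le\|a\wedge c\|/\|c\|$ and
$a\wedge b=a'\wedge b+(a_m/c_m)\,c\wedge b$, which proves \eqref{eq:6}.
Taking for $c$ a column of $k$ of largest norm, we get
\[
d(g,h)\le\max\{d(g,k),d(k,h)\}.
\]
So, for each $r\ge1$, the relation $d(g,h)\le\e^{-r}$ is symmetric and
transitive. Its characteristic function $Q_r$ therefore has the form
$\sum_E\chi_E(g)\chi_E(h)$ for a family of disjoint sets $E$, and is
positive semidefinite. Since $Q=\sum_{r\ge1}Q_r$, we obtain (F2).
\end{proof}

\begin{lemma}\label{le:5}
For every countable subgroup $\Gamma$, the kernels of Lemma \ref{le:1} and
Lemma \ref{le:4} satisfy the hypothesis of Lemma \ref{le:3}.
\end{lemma}

\begin{proof}
In the non-archimedean case $\ell$ takes integer values, so
\[
\chi_{\{\ell=m\}}=\frac{\e^{2m}}{2\pi}\int_{-\pi}^{\pi}
\e^{\ii m\theta}\,\e^{-(2+\ii\theta)\ell}\,d\theta .
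\]
Since $\pi/2<\sqrt3$, Lemma \ref{le:2} applies to the integrand and gives
$\|\chi_{\{\ell=m\}}\|_{\cM}\le\e^{2m}$. Hence
$\e^{-t\ell}=\sum_m\e^{-tm}\chi_{\{\ell=m\}}$ converges in $\cM$ for $t>2$.

In the archimedean case, we regard $\phi=\e^{-t\ell}$ as a smooth function
on $G=SL_3(\C)$. Every left-invariant derivative of $\Tr(gg^*)$, of any
order, has the form $\Tr(gYg^*)$ for a fixed matrix $Y$, and so is bounded
by a multiple of $\Tr(gg^*)$. The same holds for $\Tr((gg^*)^{-1})$.
Therefore each left-invariant derivative of $\phi$ is bounded by a multiple
of $\phi$. The Haar measure of $\{g:\Tr(gg^*)\le R\}$ grows polynomially in
$R$, so all these derivatives lie in $L_2(G)$ when $t$ is large.

Let $\Delta$ be a left-invariant Laplacian on $G$. For large $N$, cutting
off a local fundamental solution of the elliptic operator $\Delta^N$ gives
$f_1,f_2\in C_c(G)$ such that
\[
\phi=(\Delta^N\phi)*f_1+\phi*f_2 .
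\]
For $h\in L_2(G)$ and $f\in C_c(G)$, the function $h*f$ is a coefficient of
the regular representation of $G$. By (M2), its restriction to $\Gamma$ has
norm at most $\|h\|_2\|f\|_2$ in $\cM$. Approximating $\Delta^N\phi$ and
$\phi$ in $L_2(G)$ by compactly supported functions, we conclude that
$\phi|_\Gamma\in\cM_\ell$.
\end{proof}

\begin{theorem}\label{th:2}
Let $\K$ be any field. Then the conclusions of Theorem \ref{th:1} hold for
every countable subgroup $\Gamma$ of $SL_3(\K)$.
\end{theorem}

\begin{proof}
We follow the reduction which Guentner, Higson and Weinberger \cite{GHW}
used for subgroups of $GL_2(\K)$. Let $E\subset\Gamma$ be finite and let
$\epsilon>0$. It suffices to find a finitely supported $\varphi$ with
$\|\varphi\|_{\cM}\le1$ and $|\varphi-1|\le\epsilon$ on $E$. Extending a
function by zero from a subgroup amounts to composing its multiplier with a
conditional expectation, and does not increase the norm. So we may assume
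that $E$ generates $\Gamma$. Then $\Gamma\subset SL_3(A)$ for a finitely
generated ring $A$, and we may assume that $\K$ is the field of fractions
of $A$.

It is known from \cite[Section 2]{GHW} that there is a sequence of absolute
values $|\cdot|_j$ on $\K$, each either discrete non-archimedean or induced
by an embedding into $\C$, such that the set
\[
\{a\in A:|a|_j\le R_j\mbox{ for all }j\}
\]
is finite for every sequence of positive numbers $(R_j)$. By Lemma
\ref{le:5} and Lemma \ref{le:3}, for each $j$ there is $\psi_j$ in the unit
ball of $\cM$ such that $|\psi_j-1|\le2^{-j}\epsilon$ on $E$, and such that
the entries of the matrices in its support are bounded for $|\cdot|_j$. Let
$\varphi$ be a pointwise cluster point of the products
$\psi_1\cdots\psi_m$. By (M1), $\|\varphi\|_{\cM}\le1$ and
$|\varphi-1|\le\epsilon$ on $E$. The support of $\varphi$ is contained in
that of every $\psi_j$, and so is finite.
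\end{proof}

\begin{theorem}\label{th:3}
Let $\K$ be $\R$ or a non-archimedean local field, let $\Gamma$ be a
lattice in $SL_3(\K)$, and let $1<p<\infty$. The following are equivalent:
\begin{enumerate}
\item[(i)] $4/3\le p\le4$;
\item[(ii)] $L_p(VN(\Gamma))$ has the CCAP;
\item[(iii)] $L_p(VN(\Gamma))$ has a cb-basis;
\item[(iv)] $L_p(VN(\Gamma))$ has a cb-frame.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) $\Rightarrow$ (ii) is Theorem \ref{th:2}, and (iii) $\Rightarrow$ (iv)
is trivial. Since a cb-frame gives the CBAP, (iv) $\Rightarrow$ (i) is the
theorem of Lafforgue and de la Salle \cite{LS}.

(ii) $\Rightarrow$ (iii) By Malcev's theorem, every finitely generated
subgroup of $\Gamma$ is residually finite. Hence $VN(\Gamma)$ embeds,
preserving the trace, into a tracial ultraproduct of matrix algebras, and
so has the QWEP. It is known from \cite{JNRX} (see also
\cite[Section 5]{JR}) that if a von Neumann algebra $M$ has separable
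predual and the QWEP, $1<p<\infty$, and $L_p(M)$ has the CBAP, then
$L_p(M)$ has a cb-basis.
\end{proof}

\begin{remark}
By \cite[Theorem 2.5 and Corollary 3.13]{LS}, the CBAP for a lattice
implies that the ambient group has the property of completely bounded
approximation by Schur multipliers on the Schatten class $S_p$. So
$SL_3(\R)$ has this property for $4/3\le p\le4$. By \cite{LS} it fails for
all other $p$.
\end{remark}

\section{Von Neumann algebras of lattices in $SL_n(\R)$}

For $SL_4(\Z)$, the results of \cite{LS,dLS} exclude only the exponents
outside $[4/3,4]$, which does not separate it from $SL_3(\Z)$. We show in
Theorem \ref{th:4} that every $p>3$ is excluded. The method is that of
\cite{LS}. The exponent $2+2/(n-2)$ appears in \cite{dLS} for
$SL_{2n-3}(\R)$, and in \cite{PRS} for radial multipliers on $SL_n(\R)$.
The new point is that it is available in the direction of every simple
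root of $SL_n(\R)$.

Let us first fix some notation. Let $G=SL_n(\R)$ with $n\ge3$, and let
$d=n-2$. For a continuous function $\varphi$ on $G$, let
$\|\varphi\|_{(p)}$ be the supremum of the norms on $S_p^N$ of the Schur
multipliers $[\varphi(u_iv_j)]_{i,j\le N}$, over all $N$ and all
$u_i,v_j\in G$. This norm dominates $\|\varphi\|_\infty$. It is invariant
under left and right translations, and under replacing $p$ by its conjugate
exponent. We use the following results from
\cite[Theorem 1.19, Theorem 2.5 and Corollary 3.13]{LS}.

\begin{proposition}\label{pp:1}
Let $1<p<\infty$.
\begin{enumerate}
\item[(i)] If $\Lambda$ is a lattice in $G$ and $L_p(VN(\Lambda))$ has the
CBAP, then there is a net $(\varphi_\alpha)$ in $C_0(G)$, converging to $1$
uniformly on compact sets, with
$\sup_\alpha\|\varphi_\alpha\|_{(p)}<\infty$.
\item[(ii)] Let $\Omega$ be a compact metric space with a finite Borel
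measure, and let $u,v:\Omega\to G$ be continuous. Then
$\varphi(u(\omega)v(\omega'))$ is a Schur multiplier of $S_p(L_2(\Omega))$
of norm at most $\|\varphi\|_{(p)}$.
\end{enumerate}
\end{proposition}

In the next two propositions we fix $2+2/d<p<\infty$, and we choose
$0<\epsilon\le1$ such that $p\epsilon<d(p-2)/2-1$. The letter $C$ denotes
constants which depend only on $n$, $p$, $\epsilon$ and the function $f$
fixed below. Let $M=d+2$ and $\Omega=[0,1]^d\times[-M,M]$, with Lebesgue
measure.

\begin{proposition}\label{pp:2}
Let $m$ be a continuous function on $\Omega\times\Omega$ which is a Schur
multiplier of $S_p(L_2(\Omega))$ of norm at most $1$. For $-1\le t\le2$,
put
\[
I(t)=\int_{[0,1]^{2d+1}}
m\big((\xi,y),(\eta,t-y-\xi\cdot\eta)\big)\,d\xi\,d\eta\,dy .
\]
Then $|I(t)-I(t')|\le C|t-t'|^\epsilon$ for all $t,t'\in[0,1]$.
\end{proposition}

\begin{proof}
Let $\kappa$ be the difference of two smooth probability densities, both
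supported in one subinterval of $[-1,2]$ of length $\delta$. Let $T$ be the
operator on $L_2(\Omega)$ with kernel $\kappa(y+y'+\xi\cdot\eta)$ at
$((\xi,y),(\eta,y'))$. Put $L=6M$. The argument of $\kappa$ stays in
$[-L/2,L/2]$, where we can expand $\kappa$ in a Fourier series. So $T$ is a
compression of an operator on $L_2([0,1]^d\times\R/L\Z)$ which has the same
singular values as $\bigoplus_{j\in\Z}c_jE_j$. Here
\[
c_j=\int\kappa(t)\,\e^{-2\pi\ii jt/L}\,dt,
\]
and $E_j$ is the operator on $L_2([0,1]^d)$ with kernel
$\e^{2\pi\ii j\,\xi\cdot\eta/L}$. We have $c_0=0$ and
$|c_j|\le C(\delta|j|)^\epsilon$. Moreover $\|E_j\|_{S_2}=1$, and
$\|E_j\|\le(L/|j|)^{d/2}$ by Plancherel's theorem. Therefore
\[
\|T\|_{S_p}^p\le C\sum_{j\ne0}(\delta|j|)^{p\epsilon}|j|^{-d(p-2)/2}
\le C\delta^{p\epsilon}.
\]
Hence the Schur product of $m$ and $T$ has operator norm at most
$C\delta^\epsilon$. We apply it to the constant function $1$ and integrate
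over $[0,1]^{d+1}$. This gives
$|\int I(t)\kappa(t)\,dt|\le C\delta^\epsilon$. Since $I$ is continuous,
the result follows by letting the two densities concentrate at $t$ and
$t'$.
\end{proof}

Fix a smooth compactly supported probability density $f$ on $G$. For
$1\le i\le n-1$ and $t>0$, let
$a_i(t)=\diag(1,\dots,1,t,t^{-1},1,\dots,1)$, with $t$ in the $i$-th place.
We say that a positive diagonal matrix $\diag(\alpha_1,\dots,\alpha_n)\in G$
is \emph{$R$-regular} if $\alpha_j/\alpha_{j+1}\ge R$ for all $j<n$.

\begin{proposition}\label{pp:3}
Let $\|\varphi\|_{(p)}\le1$ and $\psi=f*\varphi*f$. If $r\ge2$ and $a$ is
$r^5$-regular, then
\[
|\psi(a)-\psi(a\,a_i(2))|\le Cr^{-\epsilon}\qquad(1\le i\le n-1).
\]
\end{proposition}

\begin{proof}
As an average of translates of $\varphi$, the function $\psi$ satisfies
$\|\psi\|_{(p)}\le1$. Since $f$ is smooth and $\|\varphi\|_\infty\le1$, it
also satisfies
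\begin{equation}\label{eq:7}
|\psi(hgh')-\psi(g)|\le C(\|h-1\|+\|h'-1\|)\qquad(g,h,h'\in G).
\end{equation}

Let us index the coordinates of $\xi,\eta\in[0,1]^d$ by
$\{1,\dots,n\}\setminus\{i,i+1\}$, and write $e_{jk}$ for the matrix units.
Let $w\in G$ send $e_i$ to $e_{i+1}$, send $e_{i+1}$ to $-e_i$, and fix the
other basis vectors. We define $u,v:\Omega\to G$ by
\begin{align*}
u(\xi,y)&=1-\sum_{j<i}\xi_je_{j,i+1}+\sum_{j>i+1}\xi_je_{ij}+ye_{i,i+1},\\
v(\eta,y')&=\Big(1+\sum_{j<i}\eta_je_{ij}+\sum_{j>i+1}\eta_je_{j,i+1}
+y'e_{i,i+1}\Big)w .
\end{align*}
Then $g=u(\xi,y)v(\eta,y')=(1+N)w$, where
\[
N=\sum_{j<i}(\eta_je_{ij}-\xi_je_{j,i+1})
+\sum_{j>i+1}(\xi_je_{ij}+\eta_je_{j,i+1})+ze_{i,i+1}
\]
and $z=y+y'+\sum_{j>i+1}\xi_j\eta_j$. Every principal submatrix of $N$ is
nilpotent. For $k\ne i$, the matrix $w$ preserves the span of
$e_1,\dots,e_k$ and has determinant $1$ on it. So the leading principal
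minors of $g$ of order $k\ne i$ are equal to $1$. The one of order $i$ is
\[
\det\begin{pmatrix}I_{i-1}&-(\xi_j)_{j<i}\\ (\eta_j)_{j<i}&z\end{pmatrix}
=y+y'+\xi\cdot\eta .
\]

Suppose that this minor is equal to $t\in(0,1]$. By Gauss decomposition,
$g=n_-a_i(t)n_+$ with $n_-$ lower and $n_+$ upper unitriangular. The
entries of $n_\pm$ are minors of $g$ divided by leading principal minors,
so they are bounded by $C/t$. If $D$ is $r^2$-regular, then $Dn_-D^{-1}$
and $D^{-1}n_+D$ are within $C/(r^2t)$ of the identity. Since
\[
DgD=(Dn_-D^{-1})\,D^2a_i(t)\,(D^{-1}n_+D),
\]
it follows from \eqref{eq:7} that
\begin{equation}\label{eq:8}
|\psi(DgD)-\psi(D^2a_i(t))|\le C/(r^2t).
\end{equation}

Now let $D$ be the positive square root of $a\,a_i(r)$, which is
$r^2$-regular. By Proposition \ref{pp:1}(ii), we can apply Proposition
\ref{pp:2} to $m(\omega,\omega')=\psi(Du(\omega)v(\omega')D)$. By
\eqref{eq:8}, the numbers $I(1/r)$ and $I(2/r)$ are within $C/r$ of
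$\psi(a)$ and $\psi(a\,a_i(2))$, respectively. They differ from each other
by at most $Cr^{-\epsilon}$, which completes the proof.
\end{proof}

\begin{theorem}\label{th:4}
Let $n\ge3$, let $\Lambda$ be a lattice in $SL_n(\R)$, and let
$1<p<\infty$. If $p>2+2/(n-2)$ or $p<2-2/n$, then $L_p(VN(\Lambda))$ does
not have the CBAP, and thus has no cb-frame.
\end{theorem}

\begin{proof}
Suppose that it has the CBAP, and let $(\varphi_\alpha)$ be the net from
Proposition \ref{pp:1}(i), with $\|\varphi_\alpha\|_{(p)}\le B$. The two
ranges of $p$ are conjugate, so we may assume that $p>2+2/d$. The functions
$\psi_\alpha=f*\varphi_\alpha*f$ belong to $C_0(G)$ and converge pointwise
to $1$. Let
\[
\gamma=\prod_{i=1}^{n-1}a_i(2)^{i(n-i)}
=\diag(2^{n-1},2^{n-3},\dots,2^{1-n}).
\]
We can pass from $\gamma^k$ to $\gamma^{k+1}$ by a fixed number of
multiplications by the matrices $a_i(2)$. All the intermediate matrices are
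$c4^k$-regular, where $c>0$ depends only on $n$. By Proposition \ref{pp:3},
there is $k_0$, depending only on $n$, such that
\[
|\psi_\alpha(\gamma^k)-\psi_\alpha(\gamma^{k+1})|\le CB\,4^{-k\epsilon/5}
\qquad(k\ge k_0).
\]
Since $\psi_\alpha$ vanishes at infinity, summing gives
$|\psi_\alpha(\gamma^k)|\le CB\,4^{-k\epsilon/5}$ for all $\alpha$. For a
fixed large $k$, this contradicts $\psi_\alpha(\gamma^k)\to1$.
\end{proof}

We can now compare the von Neumann algebras.

\begin{theorem}\label{th:5}
Let $\Gamma$ be a countable subgroup of $SL_3(\K)$ for some field $\K$. Let
$H$ be a countable group which contains a copy of a lattice in $SL_n(\R)$
for some $n\ge4$. Then there is no injective normal $*$-homomorphism from
$VN(H)$ into $\M_k\otimes VN(\Gamma)$, for any $k$. In particular, for
$n\ge4$, the factor $VN(PSL_n(\Z))$ is not isomorphic to any von Neumann
subalgebra of $VN(SL_3(\Z))$.
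\end{theorem}

\begin{proof}
Let $\Lambda\subset H$ be the lattice, and suppose that $VN(\Lambda)$ is
embedded in $\M_k\otimes VN(\Gamma)$. The trace of the larger algebra
restricts to a faithful normal finite trace on $VN(\Lambda)$. It has a
central density with respect to the canonical trace, so the two traces give
completely isometric $L_4$-spaces. Compression by the unit of
$VN(\Lambda)$, followed by the trace-preserving conditional expectation, is
a completely contractive projection on $L_4$. Thus $L_4(VN(\Lambda))$ is
completely complemented in $L_4(\M_k\otimes VN(\Gamma))$. The latter space
has the CCAP by Theorem \ref{th:2}, and so the former has it too. Since
$4>2+2/(n-2)$, this contradicts Theorem \ref{th:4}.

For the last assertion, note that the principal congruence subgroup of
level $3$ is a lattice in $SL_n(\R)$ which maps injectively into
$PSL_n(\Z)$.
\end{proof}

\begin{remark}
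Our results do not distinguish the factors $VN(PSL_n(\Z))$, $n\ge4$, from
one another. For $SL_4(\Z)$, the existence of a cb-frame remains undecided
here when $3/2\le p\le3$ and $p\ne2$. The proof of Lemma \ref{le:2} is
specific to $L_4$, and Theorem \ref{th:4} shows that a positive answer for
$SL_4(\Z)$ cannot come from that exponent.
\end{remark}

\end{document}
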